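\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\iso}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Isolating Towers and the Divergence of Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Coxeter group of hypergraph index $h<\infty$ has divergence $r^{h+1}$ and is strongly thick of order exactly $h$, as conjectured by Dani, Naqvi, Soroko, and Thomas. The proof rests on a lower bound for divergence in finite dimensional CAT(0) cube complexes, whose hypothesis resembles a graded form of Russell's isolated orthogonality. The same method shows that the Weil--Petersson metric on the Teichm\"uller space of the once-punctured genus two surface has cubic divergence, closing a gap left by Sultan.
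\end{abstract}

\maketitle

\section{Introduction}

The \emph{divergence} of a space measures the cost of traveling between two points while avoiding a large ball. It is linear in the Euclidean plane and exponential in the hyperbolic plane. Gersten found CAT(0) groups with quadratic divergence \cite{Ger}, and Macura and Behrstock--Dru\c{t}u later realized every integer degree \cite{Mac,BD}. Upper bounds usually come from \emph{thickness} \cite{BDM}: a space assembled from pieces of linear divergence in $h$ suitably controlled rounds of gluing has divergence at most $r^{h+1}$ \cite{BD}. Lower bounds beyond quadratic are harder, since they must account for every possible detour.

Coxeter groups have been a main testing ground for these invariants. Caprace determined their relatively hyperbolic structures \cite{Cap09}, and Behrstock, Caprace, Hagen, and Sisto showed that each of them is either thick or relatively hyperbolic \cite{BHS17}. In the right-angled case, Dani and Thomas produced polynomial divergence of every degree \cite{DT}, and Levcovitz computed the divergence of every group from a combinatorial invariant, the \emph{hypergraph index} \cite{Lev}. This index counts the rounds of merging needed to obtain the whole group from its evident product and affine subgroups; see Definition \ref{def:index}.

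Dani, Naqvi, Soroko, and Thomas extended the hypergraph index to all Coxeter systems \cite{DNST}. They proved that index $h$ gives divergence at most $r^{h+1}$ and strong thickness of order at most $h$, and they conjectured that both bounds are sharp. They verified this for $h\leq 1$ and for certain families built from right-angled groups. Our main result is the full conjecture.

\begin{thm}[Hypergraph index determines divergence]\label{thm:coxeter}
Let $(W,S)$ be a Coxeter system with $S$ finite and hypergraph index $h<\infty$. Then $W$ has divergence $r^{h+1}$ and is strongly thick of order exactly $h$.
\end{thm}

\begin{cor}[The possible divergence functions]\label{cor:spectrum}
The divergence of a one-ended Coxeter group is either a polynomial of integer degree or at least exponential. Moreover, the hypergraph index is a quasi-isometry invariant of Coxeter groups. In particular, it does not depend on the Coxeter generating set.
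\end{cor}

We phrase the hypothesis of our lower bound in analogy with Russell's criterion for relative hyperbolicity \cite{Rus}. The products in a hierarchically hyperbolic space are recorded by an orthogonality relation on a set of domains. Russell calls orthogonality \emph{isolated} if there is a family $\iso$ of proper domains such that every orthogonal pair is nested in a member of $\iso$, and no domain is nested in two members. Under a mild regularity assumption, he proves that this forces relative hyperbolicity. Thus one can control the geometry of the entire space by knowing only how the containers of its products overlap.

No such family exists in a thick space. Our hypothesis shares Russell's first requirement and spreads the second over a sequence of families $\iso_0,\iso_1,\dots$. Members of $\iso_j$ may overlap, but each connected cluster of them must fit inside one member of $\iso_{j+1}$. We call such a sequence an \emph{isolating tower}; see Definition \ref{def:tower}. We work in a CAT(0) cube complex, where sets of hyperplanes replace domains and crossing replaces orthogonality. Each level of the tower that fails to capture a geodesic adds one to the degree of our lower bound.

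\begin{thm}[Isolating towers bound divergence]\label{thm:cubical}
Let $X$ be a finite dimensional CAT(0) cube complex with an isolating tower $(\iso_j)$. Let $\gamma\colon\Z\to X$ be a combinatorial geodesic, let $p\geq1$, and suppose that the hyperplanes $H_k$ dual to the edges $\gamma([kp,kp+1])$ are pairwise disjoint. Suppose that, for some $j$ and $L$, no member of $\iso_j$ contains $L$ consecutive $H_k$. Then there is $c>0$ such that, for all large $R$ and all $n\geq R$, every path from $\gamma(-n)$ to $\gamma(n)$ that avoids the $R$--ball about $\gamma(0)$ has length at least $cR^{j+2}$.
\end{thm}

The closest earlier result is Levcovitz's lower bound for right-angled Coxeter groups \cite{Lev}. His inductively defined \emph{fences} in disk diagrams are a forerunner of our clusters. Our argument uses no diagrams. We cut a short detour into few pieces and find, by counting, an annulus across which the projection of each piece is either already large or does not change. In that annulus, the containers of successive large pieces are forced to overlap.

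The argument needs neither a group action nor local finiteness, so it also applies to Teichm\"uller space. With the Weil--Petersson metric, this space is thick of order one for every surface of complexity at least four except the once-punctured genus two surface $S_{2,1}$ \cite{BDM,BM}. Sultan proved that for $S_{2,1}$ the divergence is superquadratic and at most cubic, and left its exact order open \cite{Sul}.

\begin{thm}[The exceptional Teichm\"uller space]\label{thm:WP}
The Teichm\"uller space of $S_{2,1}$ with the Weil--Petersson metric has cubic divergence.
\end{thm}

In Theorems \ref{thm:coxeter} and \ref{thm:WP}, our contribution is the lower bound. The upper bounds are those of \cite{DNST} and \cite{Sul}.

Section \ref{sec:background} collects background. In Section \ref{sec:towers} we define isolating towers and prove Theorem \ref{thm:cubical}. Section \ref{sec:coxeter} builds a tower for each Coxeter group and deduces Theorem \ref{thm:coxeter} and Corollary \ref{cor:spectrum}. Section \ref{sec:WP} treats the Weil--Petersson metric.

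\section{Background}\label{sec:background}

\subsection{Divergence}
Fix a small $\delta>0$ and a large $\kappa$. For points $a,b,c$ of a geodesic space, consider the infimal length of a path from $a$ to $b$ that avoids the ball of radius $\delta\dist(c,\{a,b\})-\kappa$ about $c$. The \emph{divergence} at $r$ is the supremum of these lengths over all triples with $\dist(a,b)\leq r$. We say $f$ is \emph{at most} $g$ if $f(r)\leq Cg(Cr+C)+Cr+C$ for some $C$, and we identify two functions if each is at most the other. With this convention, divergence is a quasi-isometry invariant of finitely generated groups \cite{DMS}. The only property of strong thickness that we use is the following.

\begin{thm}[{\cite[Corollary 4.17]{BD}}]\label{thm:BD}
A space that is strongly thick of order at most $h$ has divergence at most $r^{h+1}$.
\end{thm}

\subsection{Cube Complexes}
Let $X$ be a CAT(0) cube complex of dimension $d<\infty$. We identify $X$ with its vertex set, with the metric of the $1$--skeleton. Paths are edge paths, and $|\alpha|$ is the length of the path $\alpha$. Each hyperplane partitions $X$ into two halfspaces. Two hyperplanes \emph{cross} if all four intersections of their halfspaces are non-empty, and at most $d$ hyperplanes can pairwise cross. A \emph{chain} of length $k$ is a sequence of hyperplanes bounding halfspaces $\hs_1\supsetneq\dots\supsetneq\hs_k$.

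A non-empty set $B\subseteq X$ is \emph{convex} if it is an intersection of halfspaces. A hyperplane \emph{crosses} $B$ if both of its halfspaces meet $B$. We write $\Sep(x,y)$ for the set of hyperplanes separating $x$ from $y$, so that $|\Sep(x,y)|=\dist(x,y)$, and we put
\[\Sep_B(x,y)=\{H\in\Sep(x,y): H\text{ crosses }B\}.\]
We use three standard facts.
\begin{enumerate}[(C1)]
\item Each $x$ has a unique closest point $x_B$ in a convex set $B$, called its \emph{gate}. The gate lies on a geodesic from $x$ to any given point of $B$, and $\Sep(x_B,y_B)=\Sep_B(x,y)$.
\item If $A$ and $B$ are convex, there are $a\in A$ and $b\in B$ such that every hyperplane in $\Sep(a,b)$ separates $A$ from $B$.
\item A subset of $\Sep(x,y)$ whose longest chain has length $k$ has at most $dk$ elements. This is Dilworth's theorem.
\end{enumerate}

For convex $B$, the \emph{depth} $\dep(x,B)$ is the maximal length of a chain of hyperplanes that separate $x$ from $B$. Thus $\dep(x,B)\leq\dist(x,B)\leq d\cdot\dep(x,B)$. For an integer $\rho\geq0$, let
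\[B_\rho=\{x\in X:\dep(x,B)\leq\rho\}.\]

\begin{lem}[Neighborhoods of convex sets]\label{lem:depth}
Let $B$ be convex, let $k=\dep(x,B)$, and let $\hs_1\supsetneq\dots\supsetneq\hs_k$ be halfspaces that contain $x$ and miss $B$. Then $\hs_t$ meets $B_\rho$ if and only if $t\leq\rho$. Consequently, $B_\rho$ is convex and $\dep(x,B_\rho)\geq\dep(x,B)-\rho$.
\end{lem}

\begin{proof}
Every point of $\hs_t$ has depth at least $t$. By (C2), there is $z\in\hs_t$ such that every halfspace containing $z$ and missing $B$ contains $\hs_t$. Any chain of such halfspaces can be continued by $\hs_{t+1},\dots,\hs_k$, so the maximality of $k$ gives $\dep(z,B)\leq t$. This proves the first claim. In particular, the halfspaces $\hs_t$ with $t>\rho$ contain $x$ and miss $B_\rho$, which gives the other two.
\end{proof}

\subsection{Coxeter Groups}
Let $(W,S)$ be a Coxeter system with $S$ finite; see \cite{Hum} for the basic theory. For $T\subseteq S$, let $W_T=\langle T\rangle$, and let $T^\perp$ be the set of elements of $S-T$ that commute with all of $T$. We call $T$ \emph{spherical} if $W_T$ is finite, and \emph{irreducible} if its Coxeter diagram is connected. The conjugates of the groups $W_T$ are the \emph{parabolic subgroups}. They are closed under intersection, and a proper inclusion between them increases the rank $|T|$. Hence every subset $Y\subseteq W$ lies in a smallest parabolic subgroup $\Pc(Y)$. The next statement follows from Deodhar's description of conjugation between parabolic subgroups.

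\begin{prop}[{\cite{Deo}, \cite[Section 3.1]{Kra}}]\label{prop:deodhar}
Let $A,T\subseteq S$ with $A$ irreducible and nonspherical. If $wW_Aw^{-1}\leq W_T$, then $A\subseteq T$ and $w\in W_TW_{A^\perp}$.
\end{prop}

The group $W$ acts on the vector space with basis $\{e_s\}_{s\in S}$, preserving the form $\ip{e_s}{e_t}=-\cos(\pi/m_{st})$. The \emph{roots} are the vectors $we_s$. Each root is positive or negative, and $s$ changes the sign of no roots other than $\pm e_s$. A root $\beta$ determines a reflection $r_\beta$, which lies in $W_T$ exactly when $\beta$ is supported on $T$. It also determines a halfspace $\{w\in W: w^{-1}\beta>0\}$.

Niblo and Reeves constructed a finite dimensional CAT(0) cube complex $X_W$ dual to these halfspaces \cite{NR}. The Cayley graph of $(W,S)$ embeds isometrically and equivariantly in its $1$--skeleton. We identify the hyperplanes of $X_W$ with the reflections of $W$. The following facts are in \cite{BH,NR}.
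\begin{enumerate}[(R1)]
\item Two distinct reflections cross if and only if they generate a finite group.
\item There is a finite set $F\subseteq\mathbb R$ such that $\ip\beta{\beta'}\in F$ whenever $r_\beta$ and $r_{\beta'}$ cross.
\item If the halfspace of $\beta$ contains the halfspace of $\beta'$, then $\ip\beta{\beta'}\geq1$.
\end{enumerate}
No two reflections of a chain commute, so they all lie in one irreducible factor of their parabolic closure. Thus the parabolic closure of a chain of length at least two is irreducible and infinite.

\subsection{The Hypergraph Index}

\begin{defn}[{Hypergraph index; \cite{DNST}}]\label{def:index}
A subset of $S$ is \emph{wide} if it has at least two nonspherical irreducible components, or has an irreducible component that is affine of rank at least $3$. A \emph{slab} is a subset $A\cup A^\perp$ that lies in no wide subset, where $A$ is a minimal nonspherical set and $A^\perp$ is non-empty and spherical.

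Let $\Lambda_0$ consist of the maximal wide subsets and the slabs. Given $\Lambda_j$, consider the equivalence relation on it generated by declaring $T\sim T'$ when $T\cap T'$ is nonspherical. Let $\widehat T$ be the union of the class of $T$, and let $\Lambda_{j+1}=\{\widehat T:T\in\Lambda_j\}$. The \emph{hypergraph index} is the least $h$ with $S\in\Lambda_h$. It is infinite if there is no such $h$ or if $S$ has no wide subset.
\end{defn}

If $A^\perp$ and $A$ are both nonspherical, then $A\cup A^\perp$ is wide. Hence, for every minimal nonspherical $A$ with $A^\perp\neq\emptyset$, the set $A\cup A^\perp$ lies in a member of $\Lambda_0$, and so in a member of each $\Lambda_j$. Since every nonspherical set contains a minimal one, we obtain
\begin{equation}\label{eq:perp}
A\subseteq T\in\Lambda_j\text{ with $A$ nonspherical}\quad\Longrightarrow\quad A^\perp\subseteq\widehat T.
\end{equation}

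\begin{thm}[\cite{DNST}]\label{thm:DNST}
If $(W,S)$ has hypergraph index $h<\infty$, then $W$ is strongly thick of order at most $h$. If $W$ is infinite and $h=\infty$, then $W$ is relatively hyperbolic.
\end{thm}

\section{Isolating Towers Bound Divergence}\label{sec:towers}

Throughout this section, $X$ is a CAT(0) cube complex of dimension $d<\infty$ and $N\geq2$ is a fixed integer.

\begin{defn}[Orthogonality and linking]
A set of hyperplanes is \emph{large} if it contains a chain of length $N$. Two sets $\mc A$ and $\mc B$ are \emph{orthogonal}, written $\mc A\perp\mc B$, if every element of $\mc A$ crosses every element of $\mc B$.

Two sets $P$ and $Q$ are \emph{linked} if $P\cap Q$ is large, or if a large subset of $P$ is orthogonal to a large subset of $Q$. A \emph{cluster} is a non-empty finite family of sets that is connected under linking. The \emph{saturation} $P^+$ consists of $P$ together with every hyperplane that crosses all elements of some large subset of $P$.
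\end{defn}

\begin{defn}[Isolating tower]\label{def:tower}
A family $\iso$ of sets of hyperplanes \emph{captures orthogonality} if, whenever $\mc A\perp\mc B$ with both sets large, $\mc A$ is contained in a member of $\iso$. An \emph{isolating tower} is a sequence of families $\iso_0,\iso_1,\dots$ satisfying the following for some $N$.
\begin{enumerate}[(i)]
\item $\iso_0$ captures orthogonality.
\item For every cluster $\mc C\subseteq\iso_j$, the set $\bigcup_{P\in\mc C}P^+$ is contained in a member of $\iso_{j+1}$.
\end{enumerate}
\end{defn}

A single set is a cluster, so each member of $\iso_j$ lies in a member of $\iso_{j+1}$. In particular, every $\iso_j$ captures orthogonality. Theorem \ref{thm:cubical} will follow from the next result.

\begin{thm}[Short paths project into one member]\label{thm:shadow}
Let $(\iso_j)$ be an isolating tower. For each $j\geq0$ there is $\epsilon_j>0$, depending only on $j$, $d$, and $N$, with the following property. Let $B$ be convex, let $r\geq1$, and let $\alpha$ be a path from $x$ to $y$ with $\dep(z,B)\geq r$ for every vertex $z$ of $\alpha$. If $|\alpha|\leq\epsilon_jr^{j+1}$ and $\Sep_B(x,y)$ is large, then $\Sep_B(x,y)$ is contained in a member of $\iso_j$.
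\end{thm}

We set $M=dN$ and $K=6M$. By (C3), any $M$ hyperplanes that separate a common pair of points form a large set.

\subsection{Crossing an annulus}\label{subsec:annulus}
All of the orthogonality in the proof comes from one observation.

\begin{lem}\label{lem:cross}
Let $B$ be convex. A hyperplane that separates $\{x,y\}$ from $B$ crosses every element of $\Sep_B(x,y)$. In particular, if $\dep(x,B)\geq\dist(x,y)+N$, then $\Sep_B(x,y)$ is orthogonal to a large set.
\end{lem}

\begin{proof}
Suppose $H'$ separates $\{x,y\}$ from $B$, and let $H\in\Sep_B(x,y)$. One side of $H'$ contains $x$ and $y$, which $H$ separates. The other side contains $B$, which $H$ crosses. Hence $H$ crosses $H'$. For the last claim, take a longest chain separating $x$ from $B$ and discard the at most $\dist(x,y)$ elements that separate $x$ from $y$.
\end{proof}

Now fix a convex set $B$ and points $x_0,\dots,x_m$. For $1\leq i\leq m$, put
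\[\mc W_i(\rho)=\Sep_{B_\rho}(x_{i-1},x_i).\]
These sets increase with $\rho$. We say that, at radius $\rho$, the index $i$ is
\begin{itemize}
\item \emph{long} if $|\mc W_i(\rho)|\geq M$;
\item \emph{short} if $|\mc W_i(\rho)|<M$ and $\mc W_i(\rho+K)=\mc W_i(\rho)$;
\item \emph{unstable} otherwise.
\end{itemize}

\begin{lem}[Instability is rare]\label{lem:rare}
Each index is unstable at no more than $M$ of the radii $0,K,2K,\dots$.
\end{lem}

\begin{proof}
The function $\rho\mapsto\min\{|\mc W_i(\rho)|,M\}$ is non-decreasing with values in $\{0,\dots,M\}$. If $i$ is unstable at $\rho$, this function increases strictly between $\rho$ and $\rho+K$.
\end{proof}

\begin{prop}[Stable annuli produce clusters]\label{prop:annulus}
Let $\iso$ capture orthogonality. Suppose that $\dep(x_i,B)\geq\rho+K$ for all $i$ and that no index is unstable at $\rho$. For each long index $i$, suppose we are given $P_i\in\iso$ containing $\mc W_i(\rho+K)$.
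\begin{enumerate}[(i)]
\item If every index is short, then $\Sep_{B_\rho}(x_0,x_m)$ is orthogonal to a large set.
\item Otherwise, there is a cluster $\mc C\subseteq\iso$ that contains every $P_i$ and satisfies
\[\Sep_{B_\rho}(x_0,x_m)\subseteq\bigcup_{P\in\mc C}P^+.\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_i$ be the set of hyperplanes that cross $B_{\rho+K}$ and separate $x_i$ from $B_\rho$. Lemma \ref{lem:depth} gives $|\sigma_i|\geq K=6M$, and any $M$ elements of $\sigma_i$ form a large set. Put $\tau_i=\sigma_{i-1}\cap\sigma_i$. By Lemma \ref{lem:cross},
\begin{equation}\label{eq:tau}
\tau_i\perp\mc W_i(\rho).
\end{equation}
A hyperplane in exactly one of $\sigma_{i-1}$ and $\sigma_i$ separates $x_{i-1}$ from $x_i$, crosses $B_{\rho+K}$, and does not cross $B_\rho$. Therefore
\begin{equation}\label{eq:diff}
(\sigma_{i-1}\cup\sigma_i)-\tau_i\subseteq\mc W_i(\rho+K)-\mc W_i(\rho).
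\end{equation}
In particular, $\sigma_{i-1}=\sigma_i$ when $i$ is short. If all indices are short, then $\sigma_0=\sigma_m$, and Item (i) follows from Lemma \ref{lem:cross}.

For Item (ii), we first attach a cluster $\mc C_i$ to each long index $i$. The set $\mc W_i(\rho)\subseteq P_i$ is large. If $\tau_i$ is also large, then \eqref{eq:tau} provides $Q_i\in\iso$ containing $\tau_i$, and $Q_i$ is linked to $P_i$. In this case let $\mc C_i=\{P_i,Q_i\}$. If $\tau_i$ is not large, then $|\tau_i|<M$, and we let $\mc C_i=\{P_i\}$. In both cases \eqref{eq:diff} shows that
\begin{equation}\label{eq:cover}
\text{fewer than $M$ elements of }\sigma_{i-1}\cup\sigma_i\text{ lie outside }\textstyle\bigcup_{P\in\mc C_i}P.
\end{equation}

Let $i<i'$ be long indices with only short indices between them, so that $\sigma_i=\sigma_{i'-1}$. By \eqref{eq:cover}, more than $4M$ elements of $\sigma_i$ lie in the union of the sets $P\cap P'$ with $P\in\mc C_i$ and $P'\in\mc C_{i'}$. There are at most four such sets, so one of them is large. Hence the union $\mc C$ of all the $\mc C_i$ is a cluster.

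Every element of $\Sep_{B_\rho}(x_0,x_m)$ lies in some $\mc W_i(\rho)$. If $i$ is long, then $\mc W_i(\rho)\subseteq P_i$. If $i$ is short, let $i'$ be a nearest long index. Then $\tau_i=\sigma_i$ is equal to $\sigma_{i'}$ or $\sigma_{i'-1}$. By \eqref{eq:cover}, some $P\in\mc C_{i'}$ contains a large subset of $\tau_i$, and then $\mc W_i(\rho)\subseteq P^+$ by \eqref{eq:tau}.
\end{proof}

\subsection{Climbing the tower}

\begin{proof}[Proof of Theorem \ref{thm:shadow}]
Since $\Sep_B(x,y)$ is large, $|\alpha|\geq1$. For $j=0$, take $\epsilon_0=1/(N+1)$. Then $r\geq(N+1)|\alpha|\geq|\alpha|+N$, so $\Sep_B(x,y)$ is orthogonal to a large set by Lemma \ref{lem:cross}. It therefore lies in a member of $\iso_0$.

Let $j\geq1$ and assume the theorem for $j-1$. Since $1\leq\epsilon_jr^{j+1}$, choosing $\epsilon_j$ small forces $r$ to be as large as we wish. Put $s=\lfloor r/2\rfloor$ and $\ell=\lfloor\epsilon_{j-1}s^j\rfloor$. For large $r$ we have $\ell\geq cr^j$, where $c=\epsilon_{j-1}/(2\cdot3^j)$. Cut $\alpha$ at vertices $x=x_0,\dots,x_m=y$ into subpaths of length at most $\ell$, with
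\[m\leq\epsilon_jr/c+1.\]
We choose $\epsilon_j$ small enough to guarantee $(mM+1)K\leq s$.

By Lemma \ref{lem:rare}, one of the $mM+1$ radii $0,K,\dots,mMK$ has no unstable index. Call it $\rho$, and note that $\rho+K\leq s$. By Lemma \ref{lem:depth}, $B_s$ is convex and $\dep(z,B_s)\geq s$ for every vertex $z$ of $\alpha$. If $i$ is long at $\rho$, then $\mc W_i(s)$ is large. Applying the inductive hypothesis to $B_s$ and the $i$th subpath gives $P_i\in\iso_{j-1}$ with
\[\mc W_i(\rho+K)\subseteq\mc W_i(s)\subseteq P_i.\]

We now apply Proposition \ref{prop:annulus} with $\iso=\iso_{j-1}$, noting that $\Sep_B(x,y)\subseteq\Sep_{B_\rho}(x,y)$. In case (i), the large set $\Sep_B(x,y)$ is orthogonal to a large set, so it lies in a member of $\iso_j$. In case (ii), it lies in a member of $\iso_j$ by Definition \ref{def:tower}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubical}]
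We may assume $L\geq N$. Let $\alpha$ be a path as in the statement. Put $t=\lfloor R/(2d)\rfloor$ and $B=\{\gamma(0)\}_t$. Every vertex $z$ of $\alpha$ has $\dep(z,\{\gamma(0)\})\geq2t$, and hence $\dep(z,B)\geq t$. The set $B$ contains the $t$--ball about $\gamma(0)$, so $H_k$ crosses $B$ whenever $|k|\leq t/p-1$.

Let $\hs_k$ be the halfspace of $H_k$ containing the forward end of $\gamma$. These halfspaces are nested. For $|k|\leq t/p-1$, the path $\alpha$ starts outside $\hs_k$ and ends inside it. Let $z_k$ be its first vertex in $\hs_k$. The $z_k$ occur in order along $\alpha$, and $z_k\notin\hs_{k+1}$ because an edge crosses only one hyperplane. Thus, when $k$ and $k+L$ are both in this range, $\Sep_B(z_k,z_{k+L})$ contains $H_{k+1},\dots,H_{k+L}$. This set is large and lies in no member of $\iso_j$. By Theorem \ref{thm:shadow}, the subpath from $z_k$ to $z_{k+L}$ is longer than $\epsilon_jt^{j+1}$. For large $R$, at least $t/(pL)$ of these subpaths have no overlap, so $|\alpha|\geq\epsilon_jt^{j+2}/(pL)$.
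\end{proof}

\section{The Divergence of Coxeter Groups}\label{sec:coxeter}

Fix a Coxeter system $(W,S)$ and an integer $N\geq2$ with $N>|F|^{|S|}$, where $F$ is the set in (R2). We regard a parabolic subgroup as a set of hyperplanes of $X_W$ by passing to the reflections it contains. Define
\[\iso_j=\{gW_Tg^{-1}:g\in W,\ T\in\Lambda_j\}.\]
We show that this is an isolating tower and then find a geodesic to which Theorem \ref{thm:cubical} applies. Hierarchical structures on Coxeter groups are studied in \cite{CCT}, but we only need the root system.

\subsection{Orthogonal families of reflections}
The next lemma is a variant of Caprace's grid lemma; see \cite{Cap06,CM}. We need a version that controls every element of $\mc A$ and allows $\mc A$ to be a single reflection, so we give a proof. It uses the known fact that the difference of two nested roots lies, up to sign, in the imaginary cone \cite{Fu}, which we reprove along the way.

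\begin{lem}[Orthogonal families]\label{lem:grid}
Suppose $\mc A\perp\mc B$ and $\mc B$ is large. There are $g\in W$ and an irreducible nonspherical $A\subseteq S$ such that the following hold.
\begin{enumerate}[(i)]
\item $gW_Ag^{-1}$ is the parabolic closure of two elements of $\mc B$.
\item $\mc A\subseteq gW_{A\cup A^\perp}g^{-1}$.
\item If $\mc A$ is large, then $A\cup A^\perp$ is wide.
\end{enumerate}
\end{lem}

\begin{proof}
The \emph{height} of a vector is the sum of its coordinates. We first note that only finitely many positive roots have height at most a given $\eta$. If $\beta$ is such a root, then $\ip\beta\beta=1$ implies $\ip\beta{e_s}\geq1/\eta$ for some $s$. Either $\beta=e_s$, or $s\beta$ is a positive root whose height is smaller by at least $2/\eta$. So $\beta=we_t$ for some $t\in S$ and some $w$ of length at most $\eta^2/2$.

Let $\beta_1,\dots,\beta_N$ be the roots of the nested halfspaces of a chain in $\mc B$. The span of the roots of $\mc A$ has a basis consisting of at most $|S|$ of those roots. By (R2) and the choice of $N$, there are $i\neq k$ such that $\beta_i$ and $\beta_k$ have the same inner products with this basis. Put $a=\beta_i$, $b=-\beta_k$, and $v=a+b$. Then $\ip v\beta=0$ for every root $\beta$ of $\mc A$, and $\ip ab\leq-1$ by (R3).

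We are free to translate the whole configuration by $W$, so we may assume $\Pc(r_a,r_b)=W_A$, where $A$ is irreducible and nonspherical. Some $u\in W_A$ takes $a$ to a simple root $e_s$ with $s\in A$. As $b\neq\pm a$, one of $u$ and $su$ takes $a$ and $b$ to roots of the same sign. After translating by this element, and replacing $(a,b)$ by $(-a,-b)$ if necessary, both roots are positive. Among the $W_A$--translates of $(a,b)$ in which both roots are positive, pass to one for which $v$ has least height. We prove the lemma for this configuration with $g=1$. Item (i) already holds.

\textbf{Item (ii):} We have $\ip va=\ip vb=1+\ip ab\leq0$. If $\ip v{e_s}>0$ for some $s\in A$, then $e_s\notin\{a,b\}$. So $sa$ and $sb$ are positive while $sv$ has smaller height than $v$, a contradiction. Thus $\ip v{e_s}\leq0$ for all $s\in A$.

The support of $v$ is the union of the supports of $a$ and $b$, and this is all of $A$ because $\Pc(r_a,r_b)=W_A$. Hence for $s\notin A$ we also have $\ip v{e_s}\leq0$, with equality exactly when $s\in A^\perp$. Put $J=\{s\in A:\ip v{e_s}=0\}$. Every positive root $\beta$ with $\ip v\beta=0$ is supported on $J\cup A^\perp$. Therefore $\mc A\subseteq W_{J\cup A^\perp}$.

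\textbf{Item (iii):} If $A^\perp$ is nonspherical, we are done, so assume it is spherical. Since $\mc A$ is large, it contains two reflections that generate an infinite group. These must lie in $W_J$. So $J$ has a nonspherical irreducible component $J'$. Let $v'$ be the part of $v$ supported on $J'$. For $s\in J'$,
\[\ip{v'}{e_s}=-\ip{v-v'}{e_s}\geq0.\]
If $J'\neq A$, this is strict for some $s\in J'$, because $A$ is irreducible and is the support of $v$.

Let $G$ be the Gram matrix of $J'$. By the Perron--Frobenius theorem, its least eigenvalue $\mu$ has an eigenvector $z$ with positive entries. Then $\mu\,z^{\top}v'=z^{\top}Gv'\geq0$, with strict inequality if $J'\neq A$. Since $J'$ is nonspherical, $G$ is not positive definite. Hence $\mu=0$ and $J'=A$, so $A$ is affine. Finally, $W_A$ contains both $r_a$ and an element of $\mc A$, and these cross. By (R1), $W_A$ is not infinite dihedral, so $|A|\geq3$.
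\end{proof}

\subsection{The tower of a Coxeter group}

\begin{lem}[Overlaps are absorbed at the next level]\label{lem:hat}
One can assign to each $P\in\iso_j$ a subgroup $\widehat P\in\iso_{j+1}$ containing $P$ so that the following hold.
\begin{enumerate}[(i)]
\item If $P,P'\in\iso_j$ intersect in an infinite subgroup, then $\widehat P=\widehat{P'}$.
\item If $A$ is irreducible and nonspherical and $kW_Ak^{-1}\leq P$, then $kW_{A\cup A^\perp}k^{-1}\leq\widehat P$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $P=gW_Tg^{-1}$ with $T\in\Lambda_j$, and put $\widehat P=gW_{\widehat T}g^{-1}$. Suppose $kW_Ak^{-1}\leq P$ as in Item (ii). Proposition \ref{prop:deodhar} gives $A\subseteq T$ and $g^{-1}k\in W_TW_{A^\perp}$. By \eqref{eq:perp}, $A^\perp\subseteq\widehat T$. Hence $g^{-1}k\in W_{\widehat T}$ and $\widehat P=kW_{\widehat T}k^{-1}$, which proves Item (ii).

For Item (i), write $P'=g'W_{T'}g'^{-1}$ in the same way. The infinite parabolic subgroup $P\cap P'$ contains some $kW_Ak^{-1}$ with $A$ irreducible and nonspherical. By the previous paragraph $A\subseteq T\cap T'$, so $\widehat T=\widehat{T'}$. Both $\widehat P$ and $\widehat{P'}$ then equal $kW_{\widehat T}k^{-1}$.
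\end{proof}

\begin{prop}\label{prop:tower}
The sequence $(\iso_j)$ is an isolating tower for $X_W$.
\end{prop}

\begin{proof}
Lemma \ref{lem:grid}(ii) and (iii) show that $\iso_0$ captures orthogonality. For the second condition, it suffices to prove that $P^+\subseteq\widehat P$ for $P\in\iso_j$, and that $\widehat P=\widehat{P'}$ whenever $P,P'\in\iso_j$ are linked.

Suppose $H$ crosses every element of a large set $\mc B\subseteq P$. Apply Lemma \ref{lem:grid} with $\mc A=\{H\}$. Then $gW_Ag^{-1}\leq P$ and $H\in gW_{A\cup A^\perp}g^{-1}$, so $H\in\widehat P$ by Lemma \ref{lem:hat}(ii).

Now let $P$ and $P'$ be linked. A large set generates an infinite group, so Lemma \ref{lem:hat}(i) applies if $P\cap P'$ is large. Otherwise there are large orthogonal sets $\mc A\subseteq P$ and $\mc B\subseteq P'$. Take $g$ and $A$ from Lemma \ref{lem:grid}. As $A\cup A^\perp$ is wide, some $Z\in\iso_j$ contains $gW_{A\cup A^\perp}g^{-1}$. Then $Z\cap P$ contains $\mc A$ and $Z\cap P'$ contains $gW_Ag^{-1}$. Both intersections are infinite, so $\widehat P=\widehat Z=\widehat{P'}$.
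\end{proof}

\subsection{A geodesic that escapes the tower}
Suppose the hypergraph index satisfies $1\leq h<\infty$. Then $S$ is nonspherical and not wide, so it has exactly one nonspherical irreducible component $S_1$. The next lemma is close to results on parabolic closures in \cite[Section 2]{CM}.

\begin{lem}\label{lem:axis}
There are a geodesic $\gamma\colon\Z\to W$ and integers $p,L\geq1$ such that the hyperplanes $H_k$ dual to $\gamma([kp,kp+1])$ are pairwise disjoint, and any $L$ consecutive $H_k$ have parabolic closure $W_{S_1}$.
\end{lem}

\begin{proof}
Let $c=s_1\cdots s_n$ be the product of the elements of $S_1$. By Speyer's theorem, every power of this word is reduced \cite{Spe}. So its powers spell a $c$--invariant geodesic $\gamma$ with $\gamma(0)=1$. Let $H_0$ be dual to $\gamma([0,1])$. The distinct hyperplanes $c^iH_0$ cannot pairwise cross, so $H_0$ is disjoint from $gH_0$ for some $g=c^q$ with $q\geq1$. Then $g$ maps the forward halfspace of $H_0$ properly into itself, and the hyperplanes $H_k=g^kH_0$ form a chain. Put $p=nq$.

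The increasing sequence $\Pc(H_0,\dots,H_k)$ stabilizes at some $P=\Pc(H_0,\dots,H_{L-1})$. Write $P=uW_Au^{-1}$. The set $A$ is irreducible and nonspherical, so $A\subseteq S_1$. We have $gPg^{-1}=\Pc(H_1,\dots,H_L)\leq P$. By Proposition \ref{prop:deodhar}, $g$ lies in $Q=uW_{A\cup A^\perp}u^{-1}$.

We claim $W_{S_1}\leq Q$. The points $u$ and $g^mu$ lie in the coset $uW_{A\cup A^\perp}$, so $\Sep(u,g^mu)\subseteq Q$. Hence all but at most $2|u|$ elements of $\Sep(1,g^m)$ lie in $Q$. If $H\in\Sep(1,c)$, then $H,gH,\dots,g^{m-1}H$ are distinct elements of $\Sep(1,g^m)$. For $m>2|u|$, one of them lies in $Q$, and so does $H$ because $g\in Q$. The elements of $\Sep(1,c)$ are the reflections $s_1,\ s_1s_2s_1,\ \dots$, which generate $W_{S_1}$. This proves the claim.

Since $W_{S_1}$ is normal in $W$, the claim gives $S_1\subseteq A\cup A^\perp$. As $S_1$ is irreducible, $A=S_1$ and $P=W_{S_1}$. Translating by powers of $g$ finishes the proof.
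\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coxeter}]
By Theorems \ref{thm:DNST} and \ref{thm:BD}, both conclusions follow once we know that the divergence is at least $r^{h+1}$. This is trivial for $h=0$, so assume $h\geq1$.

The set $S-S_1$ is spherical and commutes with $S_1$. Adding it to a subset of $S$ does not change the nonspherical components, so it lies in every maximal wide subset. It also lies in $A^\perp$ for every minimal nonspherical $A$. Hence it lies in every member of $\Lambda_0$, and so in every member of $\Lambda_{h-1}$. Since $S\notin\Lambda_{h-1}$, no member of $\Lambda_{h-1}$ contains $S_1$. As $W_{S_1}$ is normal, no member of $\iso_{h-1}$ contains $W_{S_1}$.

By Proposition \ref{prop:tower} and Lemma \ref{lem:axis}, Theorem \ref{thm:cubical} applies to $X_W$ and $\gamma$ with $j=h-1$. The Cayley graph is isometrically embedded in $X_W$, so every path in it from $\gamma(-n)$ to $\gamma(n)$ that avoids the $R$--ball about $1$ has length at least a constant multiple of $R^{h+1}$.
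\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
Finite Coxeter groups have infinite hypergraph index, so let $W$ be infinite. If $h<\infty$, the divergence is $r^{h+1}$. If $h=\infty$, then $W$ is relatively hyperbolic by Theorem \ref{thm:DNST}. Its divergence is then at least exponential if it is one-ended \cite{Sis}, and infinite otherwise. In every case, the divergence determines $h$.
\end{proof}

\section{The Weil--Petersson Metric}\label{sec:WP}

In this section $\Sigma=S_{2,1}$, and $\overline\Sigma$ is the closed surface obtained by filling in the puncture. Brock showed that the Weil--Petersson metric is quasi-isometric to the pants graph $\mc P(\Sigma)$ \cite{Bro}. For the closed surface, orthogonality in $\mc P(\overline\Sigma)$ is isolated, with one isolating domain for each separating curve \cite{Rus}. For $\Sigma$ it is not isolated. However, we will see that each cluster lies over a single isolating domain of $\overline\Sigma$. Sultan already used the forgetful map to organize the product regions of $\mc P(\Sigma)$ in this way \cite{Sul}. The new input is the counting in Section \ref{subsec:annulus}.

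\subsection{A cubical model}
A \emph{domain} is a connected essential subsurface $V\subseteq\Sigma$ of complexity at least one. Let $CV$ be its curve graph, $\pi_V$ the subsurface projection, and $d_V$ the distance between projections. We write $V\perp U$ if $V$ and $U$ are disjoint. The graphs $CV$ are uniformly hyperbolic and the maps $\pi_V\colon\mc P(\Sigma)\to CV$ are uniformly coarsely Lipschitz. There is also a constant $E$ for which the following hold \cite{MM1,MM2,Beh}.
\begin{itemize}
\item (Uniqueness) For each $\kappa$, any two sufficiently distant points $x,y$ satisfy $d_V(x,y)\geq\kappa$ for some domain $V$.
\item (Consistency) If $V$ and $U$ are neither disjoint nor nested, then every $x$ satisfies $\min\{d_V(x,\partial U),d_U(x,\partial V)\}\leq E$.
\item (Bounded geodesic image) If $V\subsetneq U$ and $d_V(x,y)\geq E$, then each geodesic in $CU$ from $\pi_U(x)$ to $\pi_U(y)$ passes within $E$ of $\pi_U(\partial V)$.
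\end{itemize}

The following is Petyt's cubulation of the mapping class group \cite{Pet}, with the annuli left out.

\begin{prop}[Cubical model]\label{prop:model}
There are a finite dimensional CAT(0) cube complex $X$ and a quasi-isometry $X\to\mc P(\Sigma)$ that is \emph{quasimedian}. That is, for each domain $V$, the induced map $\pi_V\colon X\to CV$ sends the median of any three points uniformly close to a center of the triangle spanned by their images.
\end{prop}

\begin{proof}
Bestvina, Bromberg, and Fujiwara divide the subsurfaces of $\Sigma$ into finitely many families $\mathbf Y$, each of which can be taken to consist of a single topological type \cite{BBF}. For each family they construct a hyperbolic space $\mc C(\mathbf Y)$ of finite asymptotic dimension and a map to it from the mapping class group. Distances between image points are comparable to the sum of the large projection distances over $\mathbf Y$. These maps are quasimedian by Hagen--Petyt \cite{HP}.

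For the non-annular families, the distance formula for the pants graph \cite{MM2} shows that these maps factor coarsely through $\mc P(\Sigma)$, and that their product is a quasi-isometric embedding of $\mc P(\Sigma)$. A hyperbolic space of finite asymptotic dimension is quasi-isometric to a finite dimensional CAT(0) cube complex \cite{Pet}, and quasi-isometries between hyperbolic spaces are quasimedian. So $\mc P(\Sigma)$ has a quasimedian quasi-isometric embedding in a finite dimensional CAT(0) cube complex. A coarsely connected space with such an embedding is quasimedian quasi-isometric to a finite dimensional CAT(0) cube complex \cite[Section 2]{HP}.
\end{proof}

Fix such an $X$. Every vertex of a geodesic in $X$ is the median of itself and the two endpoints. Hence halfspaces have uniformly quasiconvex images in every $CV$. The \emph{ends} of a chain $\hs_1\supsetneq\dots\supsetneq\hs_N$ are the halfspaces $A^-=X-\hs_1$ and $A^+=\hs_N$. Given a constant $D$, we say the chain \emph{spans} a domain $V$ if $d_V(A^-,A^+)\geq D$.

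\begin{lem}[From chains to domains]\label{lem:span}
There are $D\geq E$ and $N\geq2$ such that the following hold.
\begin{enumerate}[(i)]
\item If two orthogonal chains span $V$ and $U$ respectively, then $V\perp U$.
\item Every chain of length $N$ spans some domain.
\end{enumerate}
\end{lem}

\begin{proof}
For Item (i), let $A^\pm$ and $B^\pm$ be the ends of the two chains. All four sets $A^\pm\cap B^\pm$ are non-empty, and we pick a point in each. We rule out the other three relations when $D$ is large.

If $V=U$, the four points project to the corners of a geodesic quadrilateral whose sides lie near $\pi_V(A^-)$, $\pi_V(B^-)$, $\pi_V(A^+)$, $\pi_V(B^+)$, in this order. By hyperbolicity, some two opposite sides come uniformly close, which bounds $D$.

If $V\subsetneq U$, then each of $B^\pm$ contains two points at distance at least $D$ in $CV$. By bounded geodesic image and quasiconvexity, both sets $\pi_U(B^\pm)$ come uniformly close to $\pi_U(\partial V)$. This again bounds $D$. The case $U\subsetneq V$ is symmetric.

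If $V$ and $U$ are neither disjoint nor nested, then one of $\pi_V(A^\pm)$ is more than $E$ from $\pi_V(\partial U)$, and one of $\pi_U(B^\pm)$ is more than $E$ from $\pi_U(\partial V)$. The corresponding point violates consistency.

For Item (ii), fix $D$, and choose $a\in A^-$ and $a'\in A^+$ as in (C2). Since $\dist(a,a')\geq N$, uniqueness lets us make $d_V(a,a')$ as large as we like, for some $V$, by increasing $N$. For any $x\in A^-$ and $y\in A^+$, the median of $x,a,a'$ is $a$, and the median of $a,a',y$ is $a'$. So the broken geodesic in $CV$ through the images of $x,a,a',y$ has uniformly bounded Gromov products at its two corners and a long middle segment. Therefore $d_V(x,y)$ is at least $d_V(a,a')$ minus a uniform constant.
\end{proof}

We use this $N$ to define large sets, and we take $M$ and $K$ as in Section \ref{sec:towers}.

\subsection{Labeling the clusters}
Forgetting the puncture sends essential curves of $\Sigma$ to essential curves of $\overline\Sigma$ and preserves disjointness. Composing with $\pi_\Sigma$ gives a coarsely Lipschitz map $f\colon X\to C\overline\Sigma$.

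Suppose a domain $V$ is orthogonal to some other domain. Since $\chi(\Sigma)=-3$, and the only domains of Euler characteristic $-1$ are one-holed tori, there are two possibilities. Either $V$ is a one-holed torus, and we put $T_V=V$, or $\chi(V)=-2$ and the only domain disjoint from $V$ is a one-holed torus, which we call $T_V$. Let $\lambda(V)\in C\overline\Sigma$ be the image of $\partial T_V$. The boundaries of two disjoint one-holed tori in $\Sigma$ cobound a once-punctured annulus, so they are isotopic in $\overline\Sigma$. It follows that
\begin{equation}\label{eq:label}
V\perp U\quad\Longrightarrow\quad\lambda(V)=\lambda(U).
\end{equation}

Let $\iso$ be the family of all large sets of hyperplanes of $X$ that are orthogonal to some large set. By construction, $\iso$ captures orthogonality.

\begin{lem}[Labels]\label{lem:label}
There are a map $\lambda\colon\iso\to C\overline\Sigma$ and a constant $C_0$ such that the following hold.
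\begin{enumerate}[(i)]
\item $\lambda$ is constant on each cluster.
\item If $\dist(u,v)\geq M$ and $\Sep(u,v)\subseteq P\in\iso$, then $f(u)$ and $f(v)$ are within $C_0$ of $\lambda(P)$.
\item If $\Sep(u,v)$ is orthogonal to a large set, then $\dist(f(u),f(v))\leq2C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P\in\iso$. By Lemma \ref{lem:span}(ii), some chain orthogonal to $P$ spans a domain $U$, and some chain in $P$ spans a domain. By Lemma \ref{lem:span}(i), every domain spanned by a chain in $P$ is orthogonal to $U$. So all these domains have the same label by \eqref{eq:label}, and we call it $\lambda(P)$. Linked members of $\iso$ contain chains that span either a common domain or two orthogonal domains. This gives Item (i).

For Item (ii), let $u'$ be the point at distance $M$ from $u$ on a geodesic to $v$. Then $\Sep(u,u')\subseteq P$ contains a chain spanning some $V$, and $d_V(u,u')\geq E$. The domain $V$ is proper, because it is orthogonal to another domain. Since $d_\Sigma(u,u')$ is uniformly bounded, bounded geodesic image puts $\partial V$, and hence $\partial T_V$, uniformly close to $\pi_\Sigma(u)$. Thus $f(u)$ is uniformly close to $\lambda(V)=\lambda(P)$. The same argument applies to $v$.

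Item (iii) follows from Item (ii) if $\dist(u,v)\geq M$, and from the coarse Lipschitz property of $f$ otherwise.
\end{proof}

\subsection{Cubic divergence}

\begin{prop}[Progress in the closed surface]\label{prop:progress}
There is a constant $C$ with the following property. Let $B=\{o\}$ be a vertex of $X$, let $r$ be large, and let $\alpha$ be a path from $x$ to $y$ with $\dep(z,B)\geq r$ for each of its vertices $z$. Then, for some $\rho\in[r/5,r/2]$, the gates of $x$ and $y$ in $B_\rho$ satisfy
\[\dist\bigl(f(x_{B_\rho}),f(y_{B_\rho})\bigr)\leq C\bigl(|\alpha|/r^2+1\bigr).\]
\end{prop}

\begin{proof}
Put $s=\lfloor r/2\rfloor$. Cut $\alpha$ at $x=x_0,\dots,x_m=y$ into $m\leq3|\alpha|/r+1$ subpaths of length at most $s-N$. Since $\dep(x_i,B_s)\geq s$, Lemma \ref{lem:cross} shows that every $\mc W_i(s)$ is orthogonal to a large set.

At least $r/(5K)$ multiples $\rho$ of $K$ satisfy $r/5\leq\rho\leq s-K$. By Lemma \ref{lem:rare}, at one of them the number $q$ of unstable indices satisfies
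\[q\leq5KMm/r.\]
Fix this $\rho$, and let $y_i$ be the gate of $x_i$ in $B_\rho$. By (C1), $\Sep(y_{i-1},y_i)=\mc W_i(\rho)\subseteq\mc W_i(s)$. So Lemma \ref{lem:label}(iii) gives $\dist(f(y_{i-1}),f(y_i))\leq2C_0$ for every $i$, and in particular for the unstable indices.

The other indices form at most $q+1$ runs of consecutive integers. We claim that $\dist(f(y_a),f(y_b))\leq6C_0$ for each run $a+1,\dots,b$. If all of its indices are short, this follows from Proposition \ref{prop:annulus}(i) and Lemma \ref{lem:label}(iii). Otherwise, let $i_1$ and $i_2$ be its first and last long indices. By the case just treated, $f$ moves by at most $2C_0$ from $y_a$ to $y_{i_1-1}$, and by at most $2C_0$ from $y_{i_2}$ to $y_b$. For each long $i$, the set $P_i=\mc W_i(s)$ belongs to $\iso$. By Proposition \ref{prop:annulus}(ii), $P_{i_1}$ and $P_{i_2}$ lie in one cluster. Lemma \ref{lem:label}(i) and (ii) then place $f(y_{i_1-1})$ and $f(y_{i_2})$ within $C_0$ of the same vertex. This proves the claim.

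Summing gives $\dist(f(y_0),f(y_m))\leq2C_0q+6C_0(q+1)$, and the proposition follows from the bounds on $q$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WP}]
The divergence is at most cubic by \cite{Sul}. For the lower bound, let $g$ be a mapping class of $\Sigma$ that induces a pseudo-Anosov class on $\overline\Sigma$. Then $g$ has no periodic curve, so it is pseudo-Anosov as well. Let $\gamma\colon\Z\to X$ correspond to an orbit of $\langle g\rangle$ in $\mc P(\Sigma)$. This is a Morse quasi-geodesic \cite{Beh}, and $f\circ\gamma$ is a quasi-geodesic in $C\overline\Sigma$ \cite{MM1}.

Let $\alpha$ be a path from $x=\gamma(-n)$ to $y=\gamma(n)$ that avoids the $R$--ball about $o=\gamma(0)$, where $R$ is large. Apply Proposition \ref{prop:progress} with $r=\lfloor R/d\rfloor$. The gate $y_{B_\rho}$ lies on a geodesic from $o$ to $y$, and its distance from $o$ is at least $\rho$ by (C1) and Lemma \ref{lem:depth}. Since $\gamma$ is Morse, $y_{B_\rho}$ is uniformly close to some $\gamma(t)$ with $t\geq c_1r$, where $c_1>0$ is a constant. Likewise $x_{B_\rho}$ is uniformly close to some $\gamma(-t')$ with $t'\geq c_1r$. As $f\circ\gamma$ is a quasi-geodesic, there is a constant $c_2>0$ with
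\[c_2r\leq\dist\bigl(f(x_{B_\rho}),f(y_{B_\rho})\bigr)\leq C\bigl(|\alpha|/r^2+1\bigr).\]
Hence $|\alpha|$ is at least a constant multiple of $R^3$. A quasi-isometry changes the length of a path and the radius of a ball it avoids only by multiplicative and additive constants, so the same bound holds for the Weil--Petersson metric.
\end{proof}

\end{document}
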